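\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}

\def\bA{{\mathbb A}}
\def\bC{{\mathbb C}}
\def\bG{{\mathbb G}}
\def\bP{{\mathbb P}}
\def\bZ{{\mathbb Z}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\fa{{\mathfrak a}}
\def\Aut{\mathrm{Aut}}
\def\Bir{\mathrm{Bir}}
\def\Cr{\mathrm{Cr}}
\def\Mat{\mathrm{Mat}}
\def\diag{\mathrm{diag}}
\def\Spec{\operatorname{Spec}}
\def\SL{\mathsf{SL}}
\def\GL{\mathsf{GL}}
\def\PGL{\mathsf{PGL}}

\begin{document}

\title[Birationally nonlinear actions on affine space]{Actions on affine space that are not\\ linearizable in the Cremona group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
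We construct actions of finite abelian groups, and of connected semisimple groups, on complex affine space that are not stably birational to linear actions.
\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

A central question about polynomial automorphisms of complex affine space is how far a finite, or reductive, group of such automorphisms can be from a linear group. It can be asked at each step of the tower
$$
\GL_n\subset \Aut(\bA^n)\subset \Cr_n\subset \Cr_{n+1}\subset\cdots,
$$
where $\Cr_n=\Bir(\bP^n)$ is the Cremona group, acting trivially on additional variables. Kambayashi conjectured that every reductive subgroup $G\subset\Aut(\bA^n)$ is conjugate to a subgroup of $\GL_n$ already in $\Aut(\bA^n)$, and proved this for $n=2$ \cite{Kam}. Over $\bC$, there are two sources of counterexamples:
\begin{itemize}
\item total spaces of nontrivial $G$-vector bundles over representations \cite{Schwarz,Knop,MMP},
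\item cylinders $X\times\bA^1\simeq\bA^n$, with $X\not\simeq\bA^{n-1}$ and $G$ scaling the second factor. The first such $X$ was found by OpenAI in 2026; see \cite{ADWW} for this example and its generalizations.
\end{itemize}
These actions become linear in $\Cr_n$: a $G$-vector bundle is trivial near the origin, and the varieties $X$ in question are rational.

Popov proposed to study birational counterparts of problems on $\Aut(\bA^n)$ in \cite{Popov}. Two subgroups of Cremona groups are {\em stably conjugate} if they are conjugate in some $\Cr_m$. We call a subgroup {\em stably linearizable} if it is conjugate, in some $\Cr_m$, to a subgroup of $\PGL_{m+1}$. All tori, and all special groups acting generically freely, have this property \cite[Section 2]{Popov}. The weakest form of Kambayashi's conjecture in the tower above is thus:
\begin{quote}
{\em Is every finite, or reductive, subgroup of $\Aut(\bA^n)$ stably linearizable in the Cremona group?}
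\end{quote}
To our knowledge, no counterexample was available, even without stabilization. The usual obstruction, the cohomology of the Picard group \cite{BP}, always vanishes here, since the boundary divisors of a smooth equivariant compactification of $\bA^n$ form a basis of its Picard group.

In this paper, we show that the answer is negative, already for finite abelian groups. Let $C_d$ be the cyclic group of order $d$. Our main result, proved in Section~\ref{sect:finite}, is:

\begin{theo}
\label{thm:finite}
Let $d>6$ be an integer which is not a prime power, and $G$ a finite group containing $C_d^2$. Then $G$ has a faithful action on $\bA^{|G|+24}$ which is not stably linearizable. Moreover, there are infinitely many faithful actions of $G$ on affine spaces whose images are pairwise not stably conjugate.
\end{theo}

The smallest case is an action of $C_{10}^2$ on $\bA^{124}$. Connected groups are treated in Section~\ref{sect:connected}:

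\begin{theo}
\label{thm:connected}
For $d$ as above, the group $(\SL_d\times\SL_d)/\mu_d$ has a faithful action on an affine space which is not stably linearizable.
\end{theo}

The affine spaces in these theorems are cylinders over the hypersurfaces
$$
\prod_{\gamma\in G}u_\gamma=F(z)\quad\text{and}\quad \det(U)=F(z),
$$
where the zero fiber of the polynomial $F$ is an affine space. This follows Asanuma's idea of obtaining exotic actions from exotic embeddings \cite{Asa99}. The Abhyankar--Sathaye conjecture predicted that such an $F$ is a coordinate. It was recently disproved in \cite{OAI1,OAI2}, by polynomials whose general fibers are still rational. We need a birationally nontrivial example, and construct one in Section~\ref{sect:embed}, without using these results:

\begin{theo}
\label{thm:poly}
For $d$ as above, there is an $F\in\bC[z_1,\ldots,z_{13}]$ such that
$$
\bC[z_1,\ldots,z_{13}]/(F)\simeq\bC[s_1,\ldots,s_{12}],
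$$
while every fiber $\{F=c\}$ with $c\ne0$, as well as the cyclic cover $\{\lambda^d=F\}$, is irreducible and dominates a surface of positive geometric genus. In particular, none of them is unirational.
\end{theo}

The construction starts with a Koras--Russell threefold \cite{KR}. By a theorem of Dubouloz and Fasel \cite{DF}, the complement of a line in it is $\bA^1$-homotopy equivalent to a punctured plane. We prove a version of this with stable isomorphisms in place of homotopy equivalences. It yields an exotic hypersurface in $\SL_2\times\bA^9$, and we then replace $\SL_2$ by the space of all $2\times2$ matrices.

Nonuniruled fixed {\em divisors} are a classical obstruction to linearizability \cite{BB}, now incorporated in the Burnside invariants \cite{KT}; Petitjean used fixed curves to study the equivariant rationality of Koras--Russell threefolds \cite{Pet}. Our fixed loci have large codimension. We detect their geometry through chains of invariant rational curves, in Section~\ref{sect:gen}. The method does not apply to cyclic groups, and we have no examples for $p$-groups; these cases are left open.

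\section{Fixed points and rational curves}
\label{sect:gen}

\subsection*{Conventions}
We work over $k=\bC$. Varieties are irreducible, and actions are regular but not necessarily faithful. The fixed locus of a group $A$ acting on $X$ is denoted by $X^A$. A rational map from a smooth projective $A$-variety to a projective variety, which is equivariant for a finite group $A$, becomes a morphism after a sequence of blowups with smooth invariant centers \cite{RY}.

\subsection*{Invariant valuations}
The following is a valuative form of the argument of Koll\'ar and Szab\'o \cite{KS}.

\begin{lemm}
\label{lemm:val}
Let $B$ be a finite abelian group acting on a smooth variety $W$, and $\Gamma\subseteq W^B$ a closed subvariety. Then $k(W)$ has a $B$-invariant valuation whose ring dominates $\cO_{W,\Gamma}$ and has residue field $k(\Gamma)$.
\end{lemm}

\begin{proof}
The maximal ideal of $\cO_{W,\Gamma}$ is a sum of eigenspaces of $B$, so it contains a regular system of parameters $\tau_1,\ldots,\tau_c$ consisting of eigenvectors. Take the order of a function along $\tau_1=0$, then the order of its leading coefficient along $\tau_1=\tau_2=0$, and so on. This gives the required valuation, with values in $\bZ^c$, ordered lexicographically.
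\end{proof}

\subsection*{Chains of invariant curves}
Let $A$ be a finite abelian group acting on a smooth projective variety $W$. An {\em $A$-curve} is an equivariant morphism
$$
c:\bP^1\to W,
$$
where $A$ acts on $\bP^1$ by multiplication by a character. We consider the equivalence relation on $W^A$ generated by $c(0)\sim c(\infty)$, for all $A$-curves $c$. It is an equivariant analog of Manin's $R$-equivalence.

\begin{lemm}
\label{lemm:chain}
Let $A$ act on a smooth projective variety $X'$ and on $\bP^m$, and let
$$
W\to X'\times\bP^m
$$
be a sequence of blowups with smooth invariant centers. Then any two points of $W^A$ with the same image in $X'$ are equivalent.
\end{lemm}

\begin{proof}
Two distinct fixed points of a projective space span an invariant line, which is an $A$-curve joining them. This settles the case $W=X'\times\bP^m$. By induction, it suffices to show that, for the blowup $\sigma:W'\to W$ of a smooth invariant center $Z$, fixed points with equivalent images are equivalent.

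The fibers of $\sigma$ are projective spaces, so that fixed points in the same fiber are equivalent. It remains to lift an $A$-curve $c$ from $W$ to $W'$. If $c(\bP^1)\not\subseteq Z$, the lift is unique, hence equivariant. Otherwise, let $N_Z$ be the normal bundle and choose an eigenvector of $A$ in $\mathrm H^0(\bA^1,c^*N_Z)$. It defines an equivariant rational lift of $c$ to the exceptional divisor, which extends to $\bP^1$.
\end{proof}

\subsection*{An obstruction}
Let $d\ge2$, and let $\varphi\in k(\bP^2)^\times$ be such that the surface
$$
S:\quad \lambda^d=\varphi
$$
is irreducible and not uniruled.

\begin{prop}
\label{prop:obstruction}
Let $A=C_d^2$ act on a smooth variety $X$, and let
$$
\pi=(\pi_1,\ldots,\pi_r):X\to(\bP^2)^r
$$
be an $A$-invariant morphism. Assume that
\begin{itemize}
\item $\pi(X^A)$ is dense in $(\bP^2)^r$,
\item for each $i$ and each subgroup $B\subset A$ of order $d$, there is a $w\in k(X)$ with
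\begin{equation}
\label{eqn:norm}
\pi_i^*\varphi=\prod_{\gamma\in B}\gamma(w).
\end{equation}
\end{itemize}
If $X$ is equivariantly birational to $X'\times\bP^m$, for a smooth projective $A$-variety $X'$ and some action of $A$ on $\bP^m$, then $\dim X'\ge 2r$.
\end{prop}

\begin{proof}
Choose $W\to X'\times\bP^m$ as in Lemma~\ref{lemm:chain} such that $\pi$ induces a morphism on $W$, again denoted by $\pi$. For $x\in X^A$, Lemma~\ref{lemm:val} gives an invariant valuation centered at $x$, with residue field $k$. Its center on $W$ is a fixed closed point with image $\pi(x)$. Since $W^A$ is projective, we get
$$
\pi(W^A)=(\bP^2)^r.
$$

Let $\Delta\subset\bP^2$ be the support of the divisor of $\varphi$, and $\bar S\to\bP^2$ a smooth projective model of $S$ which is the \'etale cover $\lambda^d=\varphi$ over $\bP^2\setminus\Delta$. Let $\Xi$ be the union of $\Delta$ and of the images of all rational curves on $\bar S$. As $\bar S$ is not uniruled, $\Xi$ is a countable union of curves and points.

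We claim that if $c$ is an $A$-curve in $W$ and $\pi_i(c(\bP^1))\not\subseteq\Xi$, then $\pi_i\circ c$ is constant. The image of a character of $A$ has order dividing $d$, so its kernel contains a subgroup of order $d$. Thus $\Gamma=c(\bP^1)$ is fixed pointwise by some $B\subset A$ of order $d$. Let $v$ be the valuation of Lemma~\ref{lemm:val} for $B$ and $\Gamma$, and let $w$ be as in \eqref{eqn:norm}. Since $\pi_i^*\varphi$ is a unit in $\cO_{W,\Gamma}$, we have
$$
d\cdot v(w)=v(\pi_i^*\varphi)=0.
$$
Hence $w$ has a nonzero residue $\bar w\in k(\Gamma)$. As $B$ acts trivially on $k(\Gamma)$,
$$
\pi_i^*\varphi|_\Gamma=\bar w^d.
$$
It follows that $\pi_i\circ c$ lifts to $\bar S$. If it were nonconstant, its image would lie in $\Xi$. This proves the claim.

Let $Z\subset X'\times(\bP^2)^r$ be the image of $W^A$, and $Z_0$ an irreducible component of $Z$ mapping onto $(\bP^2)^r$. Choose a point of $Z_0$ whose $r$ projections to $\bP^2$ are outside $\Xi$. By Lemma~\ref{lemm:chain} and the claim, it is the only point in its fiber of $Z\to X'$. Therefore,
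$$
2r\le\dim Z_0\le\dim X'.
$$
\end{proof}

\section{Unimodular rows}
\label{sect:rows}

\subsection*{Symbols}
Let $R$ be a domain containing $k$. The matrices $H(1)$, where
$$
H(t)\in\SL_2(R[t]),\quad H(0)=1,
$$
form a normal subgroup $\cN\subset\SL_2(R)$. It contains the elementary matrices $E_{12}(q)$, $E_{21}(q)$, for $q\in R$, and thus $\SL_2(k)$. Write $[M]$ for the class of $M$ in $\SL_2(R)/\cN$. This class depends only on the first row $(r,s)$ of $M$, and we also denote it by $[r,s]$. Then
$$
[(r,s)M]=[r,s]\,[M],
$$
and, for all $q\in R$,
\begin{equation}
\label{eqn:rules}
[r,s]=[r,s+qr]=[r+qs,s]=[r,-s]=[s,r].
\end{equation}
Indeed, the sign is changed by conjugation with $\diag(\sqrt{-1},-\sqrt{-1})$, and $(s,-r)$ is obtained from $(r,s)$ by an element of $\SL_2(k)$.

The next identity is of the type satisfied by Mennicke symbols \cite{BMS}. Since we need it in $\SL_2$, we give a proof.

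\begin{lemm}
\label{lemm:symbol}
Let $(r,s)$ be a unimodular row with nonzero entries. Then
$$
[r^m,s^n]=[r,s]^{mn},\quad m,n\ge1.
$$
\end{lemm}

\begin{proof}
We first establish two relations, for arbitrary unimodular rows and $h\ne0$. The first is
\begin{equation}
\label{eqn:cancel}
[r,sh^2]=[r,s]\quad\text{if}\quad r\equiv1\pmod{h^2}.
\end{equation}
By \eqref{eqn:rules}, we may replace $s$ by $s(1-r)$, and assume that $h^2$ divides $s$. Complete $(r,s)$ to $M\in\SL_2(R)$. Subtracting a multiple of the first row from the second, we arrange that $M\equiv1\pmod{h^2}$. Put
$$
T_h(t)=E_{12}(th)E_{21}(-t/h)E_{12}(th),\qquad D(t)=T_h(t)T_1(t)^{-1}.
$$
Then $D(0)=1$, $D(1)=\diag(h,h^{-1})$, and the entries of $D(t)^{\pm1}$ lie in $h^{-1}R[t]$. Therefore,
$$
D(t)MD(t)^{-1}=1+D(t)(M-1)D(t)^{-1}\in\SL_2(R[t]).
$$
The first row of this matrix is $(r,s)$ at $t=0$, and $(r,sh^2)$ at $t=1$. This proves \eqref{eqn:cancel}.

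The second relation is
\begin{equation}
\label{eqn:mult}
[r,sh^2]=[r,s]\,[r,h^2]\quad\text{if $(r,sh)$ is unimodular.}
\end{equation}
Choose $r',c\in R$ with $rr'-ch^2=1$. Then
$$
(r,sh^2)\begin{pmatrix}r&h^2\\ c&r'\end{pmatrix}^{-1}=(r_1,\,r(s-1)h^2),
$$
where
$$
r_1=1+ch^2(1-s)=s-r'r(s-1).
$$
By \eqref{eqn:cancel} and \eqref{eqn:rules}, the class of this row is
$$
[r_1,r(s-1)]=[s,r(s-1)]=[s,-r]=[r,s],
$$
which gives \eqref{eqn:mult}.

Now let $(r,s)$ be as in the statement, and $rr'-sc=1$. The transpose of a matrix in $\SL_2(R)$ is conjugate to its inverse, so that $[r,c]=[r,s]^{-1}$. Since $-cs^2\equiv s\pmod r$, we obtain
$$
[r,s]=[r,-cs^2]=[r,c]\,[r,s^2],
$$
i.e., $[r,s^2]=[r,s]^2$. By \eqref{eqn:mult} and induction, $[r,s^n]=[r,s]^n$ for all $n\ge1$. The lemma follows from the symmetry in \eqref{eqn:rules}.
\end{proof}

\subsection*{The row of a cusp}
From now on, $d>6$ is not a prime power. Write $d=ab$, with coprime $a,b\ge2$, and choose integers $\alpha,\beta$ with
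$$
\alpha b-\beta a=1,\quad 0<\alpha<a,\quad 0<\beta<b.
$$
Put
$$
g=y_1^a-y_2^b.
$$
The punctured curve $\{g=0\}\setminus\{0\}$ is isomorphic to $\bG_m$, via $u\mapsto(u^b,u^a)$, with inverse $u=y_1^\alpha/y_2^\beta$. We use the coordinates
$$
Q:=\SL_2=\left\{\begin{pmatrix}y_1&y_2\\-p_2&p_1\end{pmatrix}:\ y_1p_1+y_2p_2=1\right\}\subset\Mat_2=\bA^4.
$$

\begin{coro}
\label{coro:cusp}
There is a $u_0\in k[Q]$ such that
\begin{itemize}
\item the row $(u_0,g)$ is unimodular and $u_0y_2^\beta\equiv y_1^\alpha\pmod g$,
\item for every morphism $\phi:Q\to Q$ with first row $(u_0,g)$, there is a morphism $\mu:\Mat_2\to Q$ with
$$
\mu(M)\phi(M)=M\quad\text{for all }M\in Q.
$$
\end{itemize}
\end{coro}

\begin{proof}
Choose $L\in\SL_2(k[Q])$ with first row $(y_2^\beta,y_1^{a-\alpha})$. The second entry of $(y_1^\alpha,y_2^{b-\beta})L^{-1}$ is $-g$; let $u_0$ be the first. Then
$$
(y_1^\alpha,y_2^{b-\beta})=(u_0,-g)L,
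$$
which implies the first assertion. By Lemma~\ref{lemm:symbol},
$$
[u_0,g]=[y_1,y_2]^{\alpha(b-\beta)-\beta(a-\alpha)}=[y_1,y_2].
$$
Hence there is a morphism $H:Q\times\bA^1\to Q$ with
$$
H(M,0)=1,\qquad H(M,1)=M\phi(M)^{-1}.
$$
For $N\in\GL_2$, set
$$
\mu(N)=H\big(\diag(1,\det(N)^{-1})N,\ \det(N)^m\big).
$$
The entries of $H(M,t)-1$ are divisible by $t$. Thus, for $m\gg0$, the entries of $\mu$ are polynomials on $\Mat_2$, and $\mu$ is the required morphism.
\end{proof}

\section{Embeddings of affine spaces}
\label{sect:embed}

In this section, we prove Theorem~\ref{thm:poly}.

\subsection*{Affine modifications}
For an ideal $I$ of a domain $P$ and a nonzero $h\in I$, let $P[I/h]\subset P[1/h]$ be the $P$-algebra generated by $h^{-1}I$. If $I$ is generated by a regular sequence $h,f_1,\ldots,f_c$, then
$$
P[I/h]=P[T_1,\ldots,T_c]/(hT_1-f_1,\ldots,hT_c-f_c).
$$
The following observation goes back to Asanuma \cite{Asa99}.

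\begin{lemm}
\label{lemm:asanuma}
Let $R$ be a domain, $0\ne h\in R$, and
$$
I\subset P=R[v_1,\ldots,v_m],\qquad I'\subset P'=R[v'_1,\ldots,v'_{m'}]
$$
ideals containing $h$. Assume that there is an $R$-isomorphism $P'/I'\simeq P/I$, sending $v_i'$ to the class of $\psi_i\in P$. Then there is an isomorphism
$$
\Spec P[I/h]\times\bA^{m'}\simeq\Spec P'[I'/h]\times\bA^{m}
$$
over $R$, under which $v_i'$ restricts to $\psi_i$ on $\Spec P[I/h]\times\{0\}$.
\end{lemm}

\begin{proof}
The kernel $I''$ of $R[v,v']\to P/I\simeq P'/I'$ is generated by $I$ and the elements $v_i'-\psi_i$. Hence $R[v,v'][I''/h]$ is a polynomial ring over $P[I/h]$, in the variables $(v_i'-\psi_i)/h$. By symmetry, it is also a polynomial ring over $P'[I'/h]$, in $m$ variables.
\end{proof}

\subsection*{A hypersurface in $\SL_2\times\bA^9$}
Put $e=a+b+1$, and let $J\subset\bA^7$ be given by
\begin{equation}
\label{eqn:J}
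x^ef=g-x,\qquad x^ew=y_1p_1+y_2p_2-1.
\end{equation}
The first equation defines a Koras--Russell threefold. We have $k[J]=P[I/x^e]$, where
$$
P=k[x,y_1,y_2,p_1,p_2],\qquad I=(x^e,\ g-x,\ y_1p_1+y_2p_2-1),
$$
since these generators form a regular sequence. In particular, $J$ is a fivefold with function field $k(x,y_1,y_2,p_1,p_2)$. Let $J_0\subset J$ be the subscheme $f=0$. Setting $x=g$ and $f=w=0$, we obtain a closed embedding
$$
\iota:Q\hookrightarrow J_0\subset J.
$$

\begin{prop}
\label{prop:SL2}
There are isomorphisms
$$
J\times\bA^7\simeq Q\times\bA^9,\qquad J_0\times\bA^7\simeq Q\times\bA^8,
$$
each of which sends $(\iota(M),0)$ to $(M,0)$, for all $M\in Q$.
\end{prop}

\begin{proof}
The scheme $J_0$ is given by $y_1p_1+y_2p_2-g^ew=1$. Writing $g^e=y_1g_1+y_2g_2$ and replacing $p_i$ by $p_i-g_iw$, we get $J_0\simeq Q\times\bA^1$, with $\iota$ as the zero section. This gives the second isomorphism.

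For the first, note that $P/I=k[Q]/(g^e)$, with $x$ acting as $g$. The first row defines a $\bG_a$-torsor $Q\to\bA^2\setminus\{0\}$, which is trivial over the affine curve $\{g=0\}\setminus\{0\}$. Thus
$$
k[Q]/(g)=k[u_0^{\pm1},t_0],
$$
with $u_0$ as in Corollary~\ref{coro:cusp} and some $t_0\in k[Q]$. Then $u_0$ is invertible modulo $g^e$, and we have a homomorphism
$$
k[x,u,v,t]/(x^e,uv-1)\to k[Q]/(g^e),\qquad (x,u,t)\mapsto(g,u_0,t_0).
$$
It is an isomorphism, since it is one on the graded rings associated with the powers of $x$ and $g$. Lemma~\ref{lemm:asanuma}, with $R=k[x]$ and $h=x^e$, gives
$$
J\times\bA^3\simeq Q_e\times\bA^5,\qquad Q_e:=\{uv-x^ew'=1\}\subset\bA^4,
$$
where $(u,x)$ restricts to $(u_0,g)$ on $\iota(Q)\times\{0\}$.

Next we use Danielewski's fiber product trick. The map $(u,x)$ makes $Q_e$ a $\bG_a$-torsor over $\bA^2\setminus\{0\}$. Its fiber product with $Q$ is a trivial torsor over both affine varieties $Q_e$ and $Q$. Hence $Q_e\times\bA^1\simeq Q\times\bA^1$, over $\bA^2\setminus\{0\}$. We obtain an isomorphism
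$$
J\times\bA^3\simeq Q\times\bA^5,\qquad(\iota(M),0)\mapsto(\phi(M),\theta(M)),
$$
where $\phi$ has first row $(u_0,g)$.

It remains to straighten the closed embedding $(\phi,\theta)$, using four more variables. Choose a morphism
$$
\nu:Q\times\bA^5\to\Mat_2,\qquad\nu(\phi(M),\theta(M))=M,
$$
extend $\theta$ to a morphism $\Mat_2\to\bA^5$, and take $\mu$ from Corollary~\ref{coro:cusp}. Apply, in this order, the following automorphisms of $Q\times\bA^5\times\Mat_2$:
\begin{align*}
(L,z,N)&\mapsto(L,\ z,\ N+\nu(L,z)),\\
(L,z,N)&\mapsto(\mu(N)L,\ z-\theta(N),\ N),\\
(L,z,N)&\mapsto(L,\ z,\ N-L).
\end{align*}
They send $(\phi(M),\theta(M),0)$ to $(\phi(M),\theta(M),M)$, then to $(M,0,M)$, and finally to $(M,0,0)$.
\end{proof}

\subsection*{Passing to affine space}
Put $\Lambda=k[J\times\bA^7]$, and let $\delta$ be a new variable. We view $\delta$ as the determinant on $\GL_2\simeq Q\times\bG_m$, and add the singular matrices, after rescaling the directions normal to $\iota(Q)$.

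\begin{prop}
\label{prop:cone}
For all $n\gg0$, there is a polynomial ring $\Pi\subset\Lambda[\delta^{\pm1}]$ in $13$ variables, containing $\delta$ and
$$
F:=\delta^{-n}f,
$$
such that $\Pi[1/\delta]=\Lambda[\delta^{\pm1}]$ and $\Pi/(F)$ is a polynomial ring in $12$ variables. Moreover, $\delta$ is a nonzerodivisor modulo $F-c$, for every $c\in k$.
\end{prop}

\begin{proof}
Let $\fa\subset\Lambda$ be the ideal of $\iota(Q)\times\{0\}$, and $\bar\fa$ its image in $\bar\Lambda=\Lambda/(f)$. By Proposition~\ref{prop:SL2}, there are matrices $M\in\SL_2(\Lambda)$ and $M'\in\SL_2(\bar\Lambda)$, whose entries generate copies $k[M]$ and $k[M']$ of $k[Q]$, and presentations as polynomial rings
\begin{align*}
\Lambda&=k[M][t_1,\ldots,t_9],&\fa&=(t_1,\ldots,t_9),\\
\bar\Lambda&=k[M'][s_1,\ldots,s_8],&\bar\fa&=(s_1,\ldots,s_8),
\end{align*}
with $M'\equiv M\pmod{\bar\fa}$. Lift the $s_i$ to $\fa$. Then $s_1,\ldots,s_8,f$ generate $\fa$, so they form a basis of the free $k[M]$-module $\fa/\fa^2$. After a $k[M]$-linear change of the variables $t_i$, we may assume that
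\begin{equation}
\label{eqn:first}
t_i\equiv s_i\quad(i\le8),\qquad t_9\equiv f\pmod{\fa^2}.
\end{equation}
These choices do not depend on $n$.

Put $M_\delta=\diag(1,\delta)M$ and $M'_\delta=\diag(1,\delta)M'$, and define
\begin{align*}
\Pi&=k[M_\delta,\ \delta^{-n}t_1,\ldots,\delta^{-n}t_9]\subset\Lambda[\delta^{\pm1}],\\
\Pi'&=k[M'_\delta,\ \delta^{-n}s_1,\ldots,\delta^{-n}s_8]\subset\bar\Lambda[\delta^{\pm1}].
\end{align*}
Both rings contain $\delta$, as a determinant, and inverting it gives $\Lambda[\delta^{\pm1}]$ and $\bar\Lambda[\delta^{\pm1}]$. Comparing dimensions, we see that they are polynomial rings in the indicated $13$, respectively $12$, generators.

Fix $q\in\fa^j$, with $j\ge1$. It is a polynomial in the $t_i$ without terms of degree $<j$, and its coefficients lie in $\delta^{-m}k[M_\delta]$, for some $m$ independent of $n$. Thus $q\in\delta^{jn-m}\Pi$, and
\begin{equation}
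\label{eqn:estimate}
q\in\delta^{(j-1)n+1}\Pi\quad\text{for }n\gg0.
\end{equation}
The same holds for $\bar\fa^j$ and $\Pi'$. For $q=f-t_9\in\fa^2$, this shows that $F\in\Pi$ and
$$
F\equiv\delta^{-n}t_9\pmod{\delta\Pi}.
$$
Hence the irreducible polynomial $\delta=\det(M_\delta)$ does not divide $F-c$, and is a nonzerodivisor modulo $F-c$. In particular, $\Pi/(F)$ is isomorphic to the image $\bar\Pi$ of $\Pi$ in $\bar\Lambda[\delta^{\pm1}]$.

In $\bar\Lambda$, the entries of $M'-M$ lie in $\bar\fa$, and the elements $s_i-t_i$, for $i\le8$, and $t_9$ lie in $\bar\fa^2$, by \eqref{eqn:first}. By \eqref{eqn:estimate} and its analog for $\Pi'$, the entries of $M'_\delta-M_\delta$ and the elements
$$
\delta^{-n}s_i-\delta^{-n}t_i\quad(i\le8),\qquad\delta^{-n}t_9
$$
belong to both $\bar\Pi$ and $\Pi'$, for $n\gg0$. Thus each of these rings contains the generators of the other, and $\bar\Pi=\Pi'$.
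\end{proof}

\subsection*{The cyclic cover}
Fix such an $n$, divisible by $d$, and identify $\Spec\Pi$ with $\bA^{13}$. The functions
$$
\xi_1=y_1^a/x,\qquad\xi_2=y_2^b/x
$$
are algebraically independent, and define a dominant rational map
$$
\xi:\bA^{13}\dashrightarrow\bP^2.
$$
Put
$$
\varphi=\xi_1^b\,\xi_2^a\,(\xi_1-\xi_2-1)\in k(\bP^2).
$$
Since $e=a+b+1$, the first equation in \eqref{eqn:J} gives $\xi^*\varphi=(y_1y_2)^df$. Therefore,
\begin{equation}
\label{eqn:key}
\xi^*\varphi=\rho^dF,\qquad\text{where }\rho=y_1y_2\,\delta^{n/d}\in k(\bA^{13})^\times.
\end{equation}

\begin{lemm}
\label{lemm:surface}
The surface $S:\lambda^d=\varphi$ is irreducible, and its smooth projective models have positive geometric genus. In particular, $S$ is not uniruled.
\end{lemm}

\begin{proof}
It is irreducible because $\varphi$ has a simple zero along a line. Consider
$$
\omega=\frac{\lambda\,\mathrm d\xi_1\wedge\mathrm d\xi_2}{\xi_1\xi_2(\xi_1-\xi_2-1)}.
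$$
Its $d$-th tensor power is the pullback of a rational pluricanonical form on $\bP^2$. The poles of the latter are along
$$
\xi_1=0,\qquad\xi_2=0,\qquad\xi_1-\xi_2=1,
$$
and the line at infinity, and have orders
$$
d-b,\qquad d-a,\qquad d-1,\qquad a+b+1.
$$
Since $\{a,b\}\ne\{2,3\}$, we have $(a-1)(b-1)>2$, so that all four orders are less than $d$. The four lines are in general position, and it follows that $\omega\wedge\bar\omega$ is integrable. A square-integrable rational $2$-form on a smooth projective surface is regular.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
The zero fiber of $F$ is $\bA^{12}$, by Proposition~\ref{prop:cone}. In particular, $F$ is irreducible, and so is
$$
D:=\{\lambda^d=F\}\subset\bA^{14}.
$$
By \eqref{eqn:key}, the map $(\xi,\rho\lambda)$ sends $D$ dominantly to $S$.

For $c\ne0$, the locus $\delta\ne0$ is dense in the fiber $\{F=c\}$. It is the \'etale cover $\delta^n=f/c$ of $(J\setminus J_0)\times\bA^7$, which is irreducible, since $f=(g-x)/x^e$ has a simple zero. Thus $\xi$ is dominant on this fiber, and $\xi^*\varphi=c\rho^d$ is a $d$-th power on it. So the fiber dominates $S$, and we conclude by Lemma~\ref{lemm:surface}.
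\end{proof}

\section{Finite groups}
\label{sect:finite}

Let $G$ be a finite group containing $A=C_d^2$, and let $F$ be the polynomial constructed in Section~\ref{sect:embed}. Consider
$$
X_G:=\Big\{\prod_{\gamma\in G}u_\gamma=F(z)\Big\}\subset\bA^{|G|}\times\bA^{13}.
$$
The group $G$ acts faithfully on $X_G$, permuting the $u_\gamma$ by left translations and fixing $z$.

\begin{lemm}
\label{lemm:affine}
We have $X_G\times\bA^{12}\simeq\bA^{|G|+24}$.
\end{lemm}

\begin{proof}
Let $R$ be the polynomial ring in the $u_\gamma$ with $\gamma\ne1$, and $h$ the product of these variables. Then $k[X_G]=P[I/h]$, for
$$
P=R[z_1,\ldots,z_{13}],\qquad I=(h,F).
$$
By Theorem~\ref{thm:poly}, we have $P/I\simeq P'/I'$ over $R$, where
$$
P'=R[s_1,\ldots,s_{12}],\qquad I'=(h).
$$
Since $P'[I'/h]=P'$, the assertion follows from Lemma~\ref{lemm:asanuma}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
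Put $N=|G|+24$, and let $G$ act on $\bA^N\simeq X_G\times\bA^{12}$ through the first factor. The composition of the projection to $\bA^{13}$ with $\xi$ is $G$-invariant. The fixed locus $X_G^A$ contains the points at which all $u_\gamma$ are equal, so it maps onto $\bA^{13}$.

Let $B\subset A$ be a subgroup of order $d$. Choose representatives $\eta_j$ of the cosets $B\backslash G$, and put $w=\rho\prod_ju_{\eta_j}$. Since $\rho$ is invariant, \eqref{eqn:key} gives
$$
\prod_{\gamma\in B}\gamma(w)=\rho^d\prod_{\gamma\in G}u_\gamma=\rho^dF=\xi^*\varphi.
$$

For $r\ge1$ and $l\ge0$, let $G$ act on $(\bA^N)^r\times\bA^l$, diagonally on the first factor and trivially on the second. The $r$ copies of $\xi$ define an invariant morphism from a dense invariant open subset to $(\bP^2)^r$. By the above and Lemma~\ref{lemm:surface}, it satisfies the assumptions of Proposition~\ref{prop:obstruction}.

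Taking for $X'$ a point, we find that $(\bA^N)^r\times\bA^l$ is not equivariantly birational to a projective space, with any action of $G$. So the action on $(\bA^N)^r$ is not stably linearizable. The case $r=1$ is the first assertion.

Taking for $X'$ a smooth projective equivariant model of $(\bA^N)^{r'}$, with the action twisted by an arbitrary automorphism of $G$, we find that the images of $G$ in $\Cr_{Nr}$ and $\Cr_{Nr'}$ are not stably conjugate when $2r>Nr'$. The values $r=1,N,N^2,\ldots$ give the second assertion.
\end{proof}

\section{Connected groups}
\label{sect:connected}

Here we use a theorem of Asanuma \cite[Corollary 3.5]{Asa87}: let $R$ be a regular ring and $R'$ a finitely generated flat $R$-algebra whose fibers over all primes of $R$ are polynomial rings in the same number of variables. Then some polynomial ring over $R'$ is isomorphic to the symmetric algebra of a finitely generated projective $R$-module. When $R$ is a polynomial ring over $k$, this module is free, by the Quillen--Suslin theorem.

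\begin{proof}[Proof of Theorem~\ref{thm:connected}]
The group $G=(\SL_d\times\SL_d)/\mu_d$, with $\mu_d$ embedded diagonally, acts faithfully on
$$
X:=\{\det(U)=F(z)\}\subset\Mat_d\times\bA^{13},
$$
via $U\mapsto g_1Ug_2^{-1}$. Let $R$ be the polynomial ring in the entries of the last $d-1$ rows of $U$. Expanding along the first row $(v_1,\ldots,v_d)$, we write the equation as
$$
c_1v_1+\cdots+c_dv_d=F(z),\qquad c_j\in R.
$$
It is nonzero over every prime of $R$, so $X$ is flat over $R$. If some $c_j$ is nonzero at a given prime, we eliminate $v_j$. If all of them vanish, the fiber is $\{F=0\}\times\bA^d$. In both cases, the fiber is an affine space of dimension $d+12$ over the residue field. By Asanuma's theorem, $X\times\bA^l$ is an affine space for $l\gg0$.

Let $H\subset G$ be the image of the diagonal $\SL_d$. Its fixed locus is
$$
X^H=\{U=\lambda\cdot1,\ \lambda^d=F(z)\}=D.
$$
The $G$-translates of $D$ cover $X\setminus\{F=0\}$, so that $D\times\bA^l$ meets every nonempty invariant open subset of $X\times\bA^l$.

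Suppose that, for some $l$, there is an equivariant birational map from $X\times\bA^l$ to a projective space with a $G$-action. It restricts to an isomorphism of dense invariant open subsets. The fixed locus of $H$ in a projective space is a disjoint union of linear subspaces. Hence the irreducible variety $D\times\bA^l$ is rational, contradicting Theorem~\ref{thm:poly}.
\end{proof}

\end{document}
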